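\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sim}{\operatorname{Sim}}
\newcommand{\Dec}{\operatorname{Dec}}
\title[Perfectly private encodings of locality three]{The optimal output locality of perfectly private randomized encodings is three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every function on binary strings has a perfectly private
randomized encoding in which each output bit depends on at most three
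input and random bits.  The decoder never returns a wrong value.  It
reports failure with probability at most $2^{-\kappa}$, for any
prescribed $\kappa$, and the construction has polynomial size for
$\mathrm{NC}^1$ and logarithmic space.  This lowers the locality four of
Applebaum, Ishai and Kushilevitz to the best possible value.  Quadratic
encodings cannot give such a result, by a theorem of Ishai and
Kushilevitz.  Our construction uses the biased cubic gate $(1+ab)w$ to
release a one-time pad exactly when three random bits form a valid
multiplication triple.  We also classify the gates that can play this
role: together with the quadratic gates, a set of three-bit gates
encodes all functions with perfect privacy if and only if one of its
members has Hamming weight three or five.
\end{abstract}
\maketitle

\section{Introduction}
A \emph{randomized encoding} of a function $f:\F_2^n\to\F_2^l$ is a map
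\[
 \widehat f:\F_2^n\times\F_2^R\longrightarrow\F_2^M
\]
whose value, for uniformly random \emph{coins} $r\in\F_2^R$, discloses
$f(x)$ and nothing else about $x$.  The encoding is \emph{perfectly
private} if there is a randomized procedure $\Sim$, the
\emph{simulator}, such that
\begin{equation}\label{eq:privacy}
 \widehat f(x,r)\ \text{ and }\ \Sim(f(x))
 \ \text{ have the same distribution for every }x.
\end{equation}
A \emph{decoder} is a map $\Dec:\F_2^M\to\F_2^l\cup\{\bot\}$, where
$\bot$ denotes failure.  We call $\widehat f$ an
\emph{$\varepsilon$-encoding} if it is perfectly private and some
decoder satisfies
\begin{equation}\label{eq:correctness}
 \begin{aligned}
 \Dec(\widehat f(x,r))&\in\{f(x),\bot\}&&\text{for all $x$ and $r$},\\
 \Pr_r\bigl[\Dec(\widehat f(x,r))=\bot\bigr]&\le\varepsilon
   &&\text{for all $x$}.
 \end{aligned}
\end{equation}
Thus a $0$-encoding is both perfectly private and perfectly correct.

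The \emph{degree} of an encoding is the largest algebraic degree of an
output bit in the variables $(x,r)$.  Its \emph{output locality}, or
simply \emph{locality}, is the largest number of these variables on
which one output bit depends.  Let $d^*$ be the least integer $d$ such
that every function has, for every $\varepsilon>0$, an
$\varepsilon$-encoding of locality at most $d$.

Ishai and Kushilevitz \cite{IK2000,IK2002} introduced these encodings
under the name of randomizing polynomials and showed that degree three
suffices for all functions.  Applebaum, Ishai and Kushilevitz
\cite{AIK2006} turned degree three into locality four, and used this to
realize many cryptographic primitives in $\mathrm{NC}^0$.  In the other
direction, a Boolean function with a nontrivial perfectly private
encoding of degree two is either quadratic or, up to complementation,
the indicator of an affine subspace \cite{IK2000}.  Since locality two
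implies degree at most two, these results give
\begin{equation}\label{eq:known}
 3\le d^*\le4.
\end{equation}
Locality three has been reached for particular primitives under coding
assumptions \cite{AIK2006,AIK2009}.  It has also been reached by
semi-private encodings, which leak some information about the input
\cite{AIK2018}.  We refer to \cite{Applebaum2017} for a survey.

The gap in \eqref{eq:known} comes down to one function of four bits,
\begin{equation}\label{eq:tau}
 \tau(x_1,x_2,x_3,x_4)=x_1x_2x_3+x_4.
\end{equation}
A perfectly private encoding of $\tau$ must have cubic output bits.  At
locality three, such a bit spends all its variables on the cubic
monomial and has none left for an additive mask.  It has odd weight, so
it is biased, and it is correlated with every linear form in its
variables.  Perfect privacy allows none of these correlations to expose
the input.

We show that the lower bound in \eqref{eq:known} is the true value.

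\begin{theorem}[Main theorem]\label{thm:main}
For every $f:\F_2^n\to\F_2^l$ and every integer $\kappa\ge1$, there is a
$2^{-\kappa}$-encoding of $f$ of locality at most three.  Consequently
\[
 \boxed{d^*=3.}
\]
Whether the decoder fails depends only on the coins.  If the output bits
of $f$ are computed by mod-$2$ branching programs of total size $s$, then
the encoding, its simulator and its decoder can be constructed and
evaluated in time polynomial in $n$, $s$ and $\kappa$.
\end{theorem}

The efficiency statement covers all functions in $\mathrm{NC}^1$ or
logarithmic space.

Our second result identifies the cubic gates responsible for this.  A
\emph{gate} is a function $\F_2^3\to\F_2$, and its \emph{weight} is the
number of points at which it equals one.  For a set $\G$ of gates, an
encoding is \emph{built from $\G$} if it has locality at most three and
each of its cubic output bits is a member of $\G$ applied to three
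distinct variables.

\begin{theorem}[Gate classification]\label{thm:gates}
For a set $\G$ of gates, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Some gate in $\G$ has weight $3$ or $5$.
\item For every $\varepsilon>0$, every function has an
$\varepsilon$-encoding built from $\G$.
\item The function $\tau$ has a perfectly private encoding built from
$\G$ whose output distributions for $\tau=0$ and $\tau=1$ are different.
\end{enumerate}
\end{theorem}

We begin with a quadratic encoding of $\tau$ that is valid when its coins
include a random triple $(\alpha,\beta,\alpha\beta)$.  Three uniform bits
supply such a triple, through a linear map, when their majority is zero.
That event is the conjunction of three clauses with two literals each.  A
three-bit gate has room for one such clause and one share of a key, and
it outputs the share only if the clause holds.  We encrypt the quadratic
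encoding with keys shared in this way.  For a valid triple every share is
released.  For an invalid triple one share of each key is withheld, and
the ciphertext is exactly uniform.  Repetition then makes failure rare.
The necessity part of Theorem~\ref{thm:gates} follows from the form of
quadratic Walsh sums over affine subspaces.

Multiplication triples are due to Beaver \cite{Beaver1991}, and
correlated coins of this kind were used to obtain quadratic encodings by
Lin, Liu and Wee \cite{LLW2020}.  Releasing a secret under a conjunction
by splitting it into shares is a standard device in conditional
disclosure of secrets \cite{GIKM2000}.  Our obstruction extends the
degree-two argument of \cite{IK2000}.  The new step is to remove the
correlated coins with three-bit gates and no loss of privacy.

The locality-four encodings of \cite{AIK2006} never fail, whereas ours
fail with an exponentially small probability.  We do not determine
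whether every function has a $0$-encoding of locality three.
Proposition~\ref{prop:failure} shows that failure cannot be eliminated in
a class of encodings that contains ours.

\section{Encoding preliminaries}
Arithmetic on bits is in $\F_2$.  Probabilities and character sums are
real numbers.  All coins are independent and uniform unless we condition
on an event.

\subsection{Combining encodings}
The following operations are standard \cite{AIK2006}.  We verify them for
the failure convention \eqref{eq:correctness}.  Note that every function
is a $0$-encoding of itself, with no coins.

\begin{lemma}[Concatenation, composition and repetition]\label{lem:combine}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\widehat f_i$ is an $\varepsilon_i$-encoding of $f_i$ for each
$i$, then $(\widehat f_i(x,r_i))_i$, with independent coins $r_i$, is a
$(\sum_i\varepsilon_i)$-encoding of $(f_i(x))_i$.
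\item Let $g(x,r)$ be an $\varepsilon$-encoding of $f$.  Let
$h((x,r),r')$ be an $\varepsilon'$-encoding of $g$, regarded as a
deterministic function of $(x,r)$.  Then $h$, with coins $(r,r')$, is an
$(\varepsilon+\varepsilon')$-encoding of $f$.
\item A list of $k$ independent copies of an $\varepsilon$-encoding of
$f$ is an $\varepsilon^k$-encoding of $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), simulate the components independently and decode them
separately.  Report failure if any component fails, and apply the union
bound.

In (b), for fixed $(x,r)$ the output of $h$ is distributed as
$\Sim_h(g(x,r))$.  Averaging over $r$ shows that it is distributed as
$\Sim_h(\Sim_g(f(x)))$.  Apply the two decoders in succession.  Neither
returns a wrong value, and one of them fails with probability at most
$\varepsilon+\varepsilon'$.

In (c), run the simulator $k$ times independently.  Decode from the first
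copy that does not fail.
\end{proof}

\subsection{Reducing degree and splitting sums}
We use the following published result.  Recall that every Boolean
function is computed by some mod-$2$ branching program.

\begin{proposition}[{Cubic encodings \cite{IK2002}; see also
\cite[Section~4]{AIK2006}}]\label{prop:cubic}
Suppose that the output bits of $f:\F_2^n\to\F_2^l$ are computed by
mod-$2$ branching programs of total size $s$.  Then $f$ has a
$0$-encoding of degree at most three.  Its monomials, simulator and
decoder can be constructed and evaluated in time polynomial in $n$ and
$s$.
\end{proposition}

The next lemma is the locality construction of \cite{AIK2006}.

\begin{lemma}[Splitting a sum]\label{lem:split}
Let $P=t_1+\cdots+t_k$, where the $t_i$ are monomials and $k\ge1$.  Take
coins $\rho_1,\ldots,\rho_k$ and $u_1,\ldots,u_{k-1}$, and put
$u_0=u_k=0$.  The $2k$ bits
\begin{equation}\label{eq:split}
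 t_i+\rho_i,\qquad u_{i-1}+\rho_i+u_i\qquad(1\le i\le k)
\end{equation}
form a $0$-encoding of $P$.  If $\deg t_i=3$, then $t_i+\rho_i$ is $\tau$
applied to four distinct variables.  Every other bit in \eqref{eq:split}
has degree at most two and locality at most three.
\end{lemma}
\begin{proof}
Each coin occurs in exactly two output bits, so the sum of the output
bits is $P$.  For a fixed input, the output determines first the $\rho_i$
and then the $u_i$.  The $2^{2k-1}$ choices of coins therefore give each
vector in $\F_2^{2k}$ with coordinate sum $P$ exactly once.  This proves
perfect correctness and privacy.  The remaining assertions can be read
from \eqref{eq:split}.
\end{proof}

\section{A quadratic encoding from a multiplication triple}
For $x\in\F_2^4$ and bits $\alpha,\beta,\delta,r_1,r_2$, define
$B=(B_1,\ldots,B_5)$ by
\begin{equation}\label{eq:B}
 \begin{aligned}
 B_1&=x_1+\alpha,&\qquad B_3&=x_2x_3+r_1,\\
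 B_2&=x_2+\beta,& B_4&=\alpha x_3+r_2,
 \end{aligned}
\end{equation}
and
\begin{equation}\label{eq:B5}
 B_5=\delta x_3+x_4+(x_1+\alpha)r_1+(x_2+\beta)r_2.
\end{equation}
Each of these polynomials has total degree at most two.

\begin{lemma}[Encoding with a valid triple]\label{lem:triple}
Let $\alpha,\beta,r_1,r_2$ be independent uniform bits, and let
$\delta=\alpha\beta$.  For every $x$, the vector $B$ is uniformly
distributed on the sixteen solutions of
\begin{equation}\label{eq:decode}
 B_1B_3+B_2B_4+B_5=\tau(x).
\end{equation}
\end{lemma}
\begin{proof}
The terms containing $r_1$ and $r_2$ cancel, leaving
\begin{align*}
 B_1B_3+B_2B_4+B_5
 &=(x_1+\alpha)x_2x_3+(x_2+\beta)\alpha x_3+\delta x_3+x_4\\
 &=\tau(x)+(\alpha\beta+\delta)x_3.
\end{align*}
Hence \eqref{eq:decode} holds.  For fixed $x$, the map
$(\alpha,\beta,r_1,r_2)\mapsto(B_1,\ldots,B_4)$ is a bijection, because
\eqref{eq:B} can be solved for $\alpha,\beta,r_1,r_2$ in this order.  The
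first four coordinates are therefore uniform, and \eqref{eq:decode}
determines the fifth.
\end{proof}

Now take three coins $a,b,c$.  Define their majority $m$ and three
\emph{guards} by
\begin{equation}\label{eq:guards}
 m=ab+ac+bc,\qquad
 \gamma_1=1+bc,\quad\gamma_2=1+ac,\quad\gamma_3=1+ab,
\end{equation}
and put
\begin{equation}\label{eq:substitution}
 \alpha=a+c,\qquad\beta=b+c,\qquad\delta=c.
\end{equation}

\begin{lemma}[The majority test]\label{lem:majority}
If $m=0$, all three guards equal one and $\delta=\alpha\beta$.
Conditional on $m=0$, the pair $(\alpha,\beta)$ is uniform.  If $m=1$, at
least one guard equals zero.  Each value of $m$ has probability $1/2$.
\end{lemma}
\begin{proof}
The four points with $m=0$ are those of Hamming weight at most one.  At
these points $ab=ac=bc=0$, and \eqref{eq:substitution} gives
\begin{center}
\begin{tabular}{c|cccc}
\toprule
$(a,b,c)$ & $000$ & $100$ & $010$ & $001$\\
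\midrule
$(\alpha,\beta,\delta)$ & $000$ & $100$ & $010$ & $111$\\
\bottomrule
\end{tabular}
\end{center}
At each of the other four points, some two coordinates equal one, and the
guard of that pair vanishes.
\end{proof}

\section{Removing the triple by conditional disclosure}
\subsection{The basic encoding}
Substitute \eqref{eq:substitution} into $B$.  The substitution is linear,
so $B$ remains quadratic.  In addition to $a,b,c,r_1,r_2$, take fifteen
coins $w_{ji}$, where $1\le j\le5$ and $1\le i\le3$.  The \emph{basic
encoding} outputs $(m,g,e)$, where
\begin{equation}\label{eq:basic}
 \boxed{g_{ji}=\gamma_iw_{ji},\qquad
        e_j=B_j+w_{j1}+w_{j2}+w_{j3}.}
\end{equation}

\begin{proposition}\label{prop:basic}
The basic encoding is a $\frac12$-encoding of $\tau$, and its decoder
fails exactly when $m=1$.  It remains perfectly private if
$\gamma_1,\gamma_2,\gamma_3$ are appended to the output.
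\end{proposition}
\begin{proof}
If $m=1$, the decoder returns $\bot$.  If $m=0$, then $g_{ji}=w_{ji}$ for
all $j,i$ by Lemma~\ref{lem:majority}.  The decoder recovers
\[
 B_j=e_j+g_{j1}+g_{j2}+g_{j3}
\]
and evaluates the left side of \eqref{eq:decode}.  Since
$\delta=\alpha\beta$, the result is $\tau(x)$.

We prove privacy with the guards appended.  The bit $m$ does not involve
$x$, so it is enough to examine the distribution conditional on each of
its values.

First condition on $m=0$.  The guards are constant, and the output is a
fixed function of $(B,w)$.  The array $w$ is uniform and independent of
$B$.  By Lemmas~\ref{lem:majority} and~\ref{lem:triple}, the distribution
of $B$ depends only on $\tau(x)$.  The same is therefore true of the
output.

Next fix any $(a,b,c)$ with $m=1$, and choose $i$ with $\gamma_i=0$.  Fix
also $r_1,r_2$ and all $w_{ji'}$ with $i'\ne i$.  The values of $m$, the
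guards and the entire array $g$ are now fixed and do not involve $x$.  In
particular, $g_{ji}=0$ whatever the value of $w_{ji}$.  The remaining
coins $w_{1i},\ldots,w_{5i}$ are added to $e_1,\ldots,e_5$, respectively,
so $e$ is uniform on $\F_2^5$.  Averaging over the fixed coins shows that
the output conditional on $m=1$ has the same distribution for all $x$.

Thus the output distribution depends only on $y=\tau(x)$.  To simulate
it, run the encoding on the input $(0,0,0,y)$.
\end{proof}

\subsection{Locality three}
\begin{proposition}\label{prop:tau}
For every $k\ge1$, the function $\tau$ has a $2^{-k}$-encoding of
locality three with $84k$ output bits and $83k$ coins.  Exactly $15k$
output bits are cubic, and each has the form $(1+ab)w$ for three coins
$a,b,w$.
\end{proposition}
\begin{proof}
The bit $m$ and the fifteen bits $g_{ji}$ already have locality three.
Writing $W_j=w_{j1}+w_{j2}+w_{j3}$, the other five bits are
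\begin{align*}
 e_1&=x_1+a+c+W_1,\\
 e_2&=x_2+b+c+W_2,\\
 e_3&=x_2x_3+r_1+W_3,\\
 e_4&=ax_3+cx_3+r_2+W_4,\\
 e_5&=cx_3+x_4+x_1r_1+ar_1+cr_1+x_2r_2+br_2+cr_2+W_5.
\end{align*}
They contain $6+6+5+6+11=34$ monomials, all of degree at most two.
Replace each $e_j$ by its encoding from Lemma~\ref{lem:split}.  This uses
$68$ output bits, each of locality at most three and degree at most two,
and $63$ new coins.

By Lemma~\ref{lem:combine}(a) and (b), the result is a
$\frac12$-encoding of $\tau$.  It has $16+68=84$ output bits and
$20+63=83$ coins.  Take $k$ independent copies and apply
Lemma~\ref{lem:combine}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with the cubic $0$-encoding of Proposition~\ref{prop:cubic}, and
apply Lemma~\ref{lem:split} to each nonzero output polynomial.  By
Lemma~\ref{lem:combine}, we obtain a $0$-encoding $h$ of $f$.  Each output
bit of $h$ is either an instance of $\tau$, or has degree at most two and
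locality at most three.

Let $N$ be the number of instances of $\tau$.  If $N=0$, the encoding $h$
already has the required locality.  Otherwise put
\[
 k=\kappa+\lceil\log_2N\rceil.
\]
Replace each instance by the encoding of Proposition~\ref{prop:tau}, with
fresh coins, and keep the other output bits.  By
Lemma~\ref{lem:combine}(a), this is an $N2^{-k}$-encoding of $h$.  By part
(b) of the same lemma, it is a $2^{-\kappa}$-encoding of $f$.  Its
locality is three.

The decoder fails exactly when all $k$ majority bits of some instance
equal one.  This event involves only coins.  Each instance adds $O(k)$
operations to the encoding, simulator and decoder, so the efficiency
statement follows from Proposition~\ref{prop:cubic}.

We have shown that $d^*\le3$.  The inequality $d^*\ge3$ follows from
\cite{IK2000}, and also from Proposition~\ref{prop:obstruction} below,
applied to $\tau$.
\end{proof}

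\section{A Walsh obstruction for quadratic and conjunction gates}
A \emph{flat} is the solution set of a system of affine equations over
$\F_2$; it may be empty.  Call a real function on $\F_2^n$ a \emph{flat
phase} if it has the form
\begin{equation}\label{eq:phase}
 \varphi(x)=C\,\one_A(x)(-1)^{Q(x)},
\end{equation}
where $C\in\mathbb R$, the set $A$ is a flat, and $\deg Q\le2$.  Call a
Boolean function $f$ \emph{exceptional} if $\deg f\le2$, or if one of $f$
and $1+f$ is the indicator of a flat.

The function $\tau$ is not exceptional.  It has degree three, and each of
its level sets contains half of $\F_2^4$.  A flat of that size is a
hyperplane, whose indicator is affine.

\begin{lemma}[Partial Walsh sums]\label{lem:sum}
If $\psi(x,r)$ is a flat phase, then so is $x\mapsto\E_r\psi(x,r)$.
\end{lemma}
\begin{proof}
By induction it suffices to sum over one bit $r$.  Write
\[
 \psi(x,r)=C\,\one_A(x,r)(-1)^{Q_0(x)+rL(x)},
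\]
with $Q_0$ quadratic and $L$ affine.  If no defining equation of $A$
contains $r$, then $A=A'\times\F_2$ and
\[
 \sum_r\psi(x,r)=2C\,\one_{A'\cap\{L=0\}}(x)(-1)^{Q_0(x)}.
\]
Otherwise one defining equation reads $r=K(x)$, with $K$ affine.
Substituting it into the other equations gives a flat $A'$, and
\[
 \sum_r\psi(x,r)=C\,\one_{A'}(x)(-1)^{Q_0(x)+K(x)L(x)}.
\]
Both expressions have the form \eqref{eq:phase}.
\end{proof}

\begin{lemma}[Two-valued phases]\label{lem:two-values}
Let $f$ be a Boolean function that is not exceptional.  A flat phase
whose value at $x$ depends only on $f(x)$ is constant.
\end{lemma}
\begin{proof}
Suppose that such a phase $\varphi$ is not constant.  It then takes
exactly two values, and its level sets are those of $f$.  In
\eqref{eq:phase} we have $C\ne0$ and $A\ne\varnothing$.  If
$A\ne\F_2^n$, one of the two values is zero, and the other level set is
$A$.  If $A=\F_2^n$, the values are $\pm C$, and $f$ is $Q$ or $1+Q$.  In
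both cases $f$ is exceptional, a contradiction.
\end{proof}

The following proposition reduces to the characterization in
\cite{IK2000} when all output bits are quadratic.  It places no
restriction on locality.

\begin{proposition}\label{prop:obstruction}
Let $\widehat f$ be a perfectly private encoding of a Boolean function
$f$ that is not exceptional.  Suppose that every output bit of
$\widehat f$ is an exceptional function of $(x,r)$.  Then the
distribution of $\widehat f(x,r)$ does not depend on $x$.
\end{proposition}
\begin{proof}
Complementing an output bit affects neither the hypothesis nor the
conclusion.  We may therefore write the output as $(u,v)$, where each
$u_i$ has degree at most two and each $v_j$ is the indicator of a flat.
Consider the real functions
\[
 T_{\lambda,J}(u,v)=(-1)^{\lambda\cdot u}\prod_{j\in J}v_j,
\]
where $\lambda$ is any binary vector and $J$ is any set of indices.  They
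span all real functions of $(u,v)$, since each of $\{1,(-1)^z\}$ and
$\{1,z\}$ spans the real functions of one bit $z$.

An intersection of flats is a flat, so
$T_{\lambda,J}(\widehat f(x,r))$ is a flat phase in $(x,r)$.  By
Lemma~\ref{lem:sum}, its average over $r$ is a flat phase in $x$.  Perfect
privacy makes this average a function of $f(x)$, and
Lemma~\ref{lem:two-values} makes it constant.  By linearity, the
probability of each output string is independent of $x$.
\end{proof}

\section{Classification of gates and the failure probability}
\subsection{A normal form for weights three and five}
The coefficient of $z_1z_2z_3$ in a gate is the parity of its weight.
Gates of even weight thus have degree at most two.  A gate of weight $1$
or $7$ is the indicator of a point or its complement.  The remaining
gates have a common form.

\begin{lemma}[Guarded form]\label{lem:normal}
If a gate $G$ has weight $3$ or $5$, then there are a constant
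$\sigma\in\F_2$ and an affine bijection $z\mapsto(y,y',w)$ of $\F_2^3$
such that
\begin{equation}\label{eq:normal}
 G(z)=\sigma+(1+yy')w.
\end{equation}
\end{lemma}
\begin{proof}
Choose $\sigma$ so that $G+\sigma$ has weight three.  Three distinct
points over $\F_2$ are affinely independent.  Hence some affine bijection
takes the support of $G+\sigma$ to $\{001,011,101\}$, which is the
support of $(1+yy')w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gates}]
To prove that (ii) implies (iii), take a $\frac12$-encoding of $\tau$.
Its decoder returns $0$ with positive probability when $\tau=0$, and
never does so when $\tau=1$.  The two distributions are therefore
different.

If (i) fails, every output bit of an encoding built from $\G$ is
exceptional.  Proposition~\ref{prop:obstruction} then contradicts (iii).
Thus (iii) implies (i).

Finally, assume (i), and write a gate $G\in\G$ in the form
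\eqref{eq:normal}.  The coordinates $y,y',w$ need not be single
variables, so $G$ cannot simply be substituted into \eqref{eq:basic}.  We
apply it to fresh coins and test whether they match the intended
arguments.

Keep the coins $a,b,c,r_1,r_2$, and let $(p_i,p_i')$ be $(b,c)$, $(a,c)$,
$(a,b)$ for $i=1,2,3$, respectively.  For each of the fifteen pairs
$(j,i)$, take fresh coins $z_{ji}\in\F_2^3$.  Write
$(y_{ji},y'_{ji},w_{ji})$ for their coordinates in \eqref{eq:normal}.
Let $\ell=(\ell_1,\ldots,\ell_{30})$ list the affine forms
\[
 y_{ji}+p_i,\qquad y'_{ji}+p_i'.
\]
With further coins $s_{j\nu}$, output $m$, the vector $\ell$, the fifteen
bits $G(z_{ji})$, and
\[
 e_j'=B_j+w_{j1}+w_{j2}+w_{j3}+\sum_{\nu=1}^{30}s_{j\nu}\ell_\nu
 \qquad(1\le j\le5).
\]

The vector $\ell$ is uniform and independent of $(a,b,c,r_1,r_2,w)$.
Conditional on $\ell=0$, we have $G(z_{ji})=\sigma+g_{ji}$ and
$e'_j=e_j$.  The output is then the basic encoding, up to fixed
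complementations and constant coordinates.

If $\ell\ne0$, fix all coins other than the $s_{j\nu}$.  The vector $e'$
is then uniform, while the other output bits are fixed and do not involve
$x$.  In this case the decoder reports failure.

By Proposition~\ref{prop:basic}, we have constructed a
$(1-2^{-31})$-encoding of $\tau$.  All its output bits other than the
$G(z_{ji})$ have degree at most two.  After splitting them by
Lemma~\ref{lem:split}, the encoding is built from $\G$.  Repetition makes
its failure probability arbitrarily small.  Using it in place of
Proposition~\ref{prop:tau} in the proof of Theorem~\ref{thm:main} gives
(ii).
\end{proof}

\subsection{Encodings with disclosable guards}
Consider a perfectly private encoding of locality three.  We say that it
has \emph{disclosable guards} if its output gates of weight $3$ or $5$
can be written in the form \eqref{eq:normal} so that appending all the
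bits $1+yy'$ to the output preserves perfect privacy.  The encodings in
Theorem~\ref{thm:main} have this property.  Indeed, by
Proposition~\ref{prop:basic}, the guards may be included in the basic
encoding before the later steps are applied.

\begin{proposition}[A lower bound on failure]\label{prop:failure}
Let $f$ be a Boolean function that is not exceptional.  Suppose that
$\widehat f$ is an $\varepsilon$-encoding of $f$ of locality three, with
disclosable guards and $t$ cubic output bits.  Then
\[
 \varepsilon\ge8^{-t}.
\]
\end{proposition}
\begin{proof}
Associate with the $i$th cubic output bit a flat $A_i$ in the space of
pairs $(x,r)$.  For a gate of weight $1$ or $7$, let $A_i$ be the set on
which it takes its rarer value.  For a gate of weight $3$ or $5$, let
$A_i$ be the set $y=y'=1$ on which its guard vanishes.  In either case
$A_i$ has codimension at most three.  The output bit is constant on $A_i$
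and agrees with an affine function outside $A_i$.

Choose a maximal subfamily of the $A_i$ with nonempty intersection, and
call the intersection $A$.  Its density is at least $8^{-t}$.  By
maximality, each $A_i$ either contains $A$ or is disjoint from it.  Hence
every output bit agrees on $A$ with a polynomial of degree at most two.
By Lemma~\ref{lem:sum},
\[
 \varphi_\lambda(x)
  =\E_r\Bigl[\one_A(x,r)(-1)^{\lambda\cdot\widehat f(x,r)}\Bigr]
\]
is a flat phase for every $\lambda$.

Membership in $A$ is determined by the output together with the guards.
Since the guards are disclosable, $\varphi_\lambda(x)$ depends only on
$f(x)$.  It is therefore constant by Lemma~\ref{lem:two-values}.  Walsh
inversion shows that
\[
 \mu(o)=\Pr_r\bigl[(x,r)\in A,\ \widehat f(x,r)=o\bigr]
\]
is independent of $x$ for every output string $o$.  The total mass of
$\mu$ is thus the density of $A$.  A string with $\mu(o)>0$ occurs for
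both values of $f$, so the decoder must return $\bot$ on it.  This gives
$\varepsilon\ge8^{-t}$.
\end{proof}

Together with Proposition~\ref{prop:tau}, this shows that
$\Theta(\kappa)$ cubic output bits are necessary and sufficient for a
$2^{-\kappa}$-encoding of $\tau$ of locality three with disclosable
guards.

\section{Conclusion}
Three variables per output bit suffice to encode every function with
perfect privacy, with a decoder that is never wrong and fails with
exponentially small probability.  Two variables do not suffice, so
\[
 \boxed{d^*=3.}
\]
The construction encrypts a quadratic encoding and releases the keys
exactly when its multiplication triple is valid.  Any gate of weight
three or five can release the keys, and no combination of the other
three-bit gates can replace it.

It remains open whether the failure probability can be made exactly zero
at locality three.  By the reduction used for Theorem~\ref{thm:main},
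this is a question about the single function $x_1x_2x_3+x_4$.  By
Proposition~\ref{prop:failure}, such an encoding would have to rely on
the secrecy of its guards.

\end{document}
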